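\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{subsection}

\newcommand\bA{{\mathbb A}}
\newcommand\bC{{\mathbb C}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\cO{{\mathcal O}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fu{{\mathfrak u}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
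\newcommand\id{\operatorname{id}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Spin{\operatorname{Spin}}

\title{\'Etale parametrizations of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every flag variety of dimension $n \geq 2$ is the image of
an \'etale morphism from the affine $n$-space. The same holds for a
large class of wonderful varieties, which includes the wonderful
compactifications of all adjoint semisimple groups. We then show that
every connected homogeneous complex manifold of dimension $n$, compact
or not, is the image of a locally biholomorphic map from $\bC^n$. This
answers, for all homogeneous manifolds, a question of Forstneri\v c on
Oka manifolds.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
\label{sec:introduction}

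Let $X$ be a connected complex manifold of dimension $n$. By a theorem
of Forn{\ae}ss and Stout \cite{FS77}, there is a surjective, locally
biholomorphic map from the polydisc to $X$. The existence of such a map
with source $\bC^n$ is a much stronger condition; we call it a
{\it holomorphic \'etale parametrization} of $X$. When $X$ is an
algebraic variety, we may also ask for an {\it algebraic \'etale
parametrization}, that is, a surjective \'etale morphism $\bA^n \to X$.

\medskip

Much is known if ramification is allowed. Forstneri\v c \cite{Fo17}
showed that every connected Oka manifold of dimension $n$ is a
holomorphic image of $\bC^n$, and the converse has been obtained
recently in \cite[Cor.~4.4]{AD26}. Every complete, algebraically
subelliptic variety is the image of a morphism from $\bA^n$, by
\cite{Fo17} again; for noncomplete varieties, see \cite{Ar23,Ku22}. For
the projective space, de Jong \cite{dJ} gave an explicit surjective
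morphism $\bA^n \to \bP^n$ which is flat and quasi-finite. In the
introduction of \cite{Fo17}, Forstneri\v c raised the question whether
every Oka manifold admits a holomorphic \'etale parametrization. General
position arguments do not help here, since the ramification locus of a
map between manifolds of equal dimension is a divisor.

\medskip

The basic examples of Oka manifolds are the homogeneous spaces of
complex Lie groups, by work of Grauert. In this article, we answer the
question for all of them: {\it every connected homogeneous complex
manifold admits a holomorphic \'etale parametrization}
(Thm.~\ref{thm:hom}). We make no claim about arbitrary Oka manifolds.

\medskip

For complete homogeneous varieties, we also settle the algebraic
problem: {\it such a variety of positive dimension admits an algebraic
\'etale parametrization if and only if it is a flag variety other than
$\bP^1$} (Thm.~\ref{thm:flag}). Thus, all Grassmannians and quadrics of
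dimension at least $2$ are \'etale images of an affine space. The method
applies to many nonhomogeneous wonderful varieties as well
(Thm.~\ref{thm:won}), for example, to the wonderful compactification of
any adjoint semisimple group (Cor.~\ref{cor:group}).

\medskip

Our algebraic parametrizations are obtained by moving a hypersurface.
Let $C$ be a Schubert cell of codimension $1$ in a flag variety $X$
under a semisimple group $G$. Then $C$ is an affine space, a maximal
parabolic subalgebra $\fp$ is tangent to $C$, and a principal nilpotent
element $f$ is everywhere transversal to $C$. So any curve $g(t)$ in $G$
such that $g^{-1} g' \in f + \fp$ yields an \'etale map
$(t,c) \mapsto g(t) \cdot c$. The main point is that this differential
relation has enough {\it polynomial} solutions for the map to be
surjective; this follows from an approximation theorem
(Prop.~\ref{prop:app}). The relation is a parabolic version of that of
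Drinfeld and Sokolov \cite{DS85}. For $X = \bP^n$, its simplest solution
gives the variety of polynomials with a marked simple root
(Example \ref{ex:root}). Marked roots, and the closely related ``tangent
sweeps'' of Speyer, underlie Alp\"oge's counterexample to the Jacobian
conjecture; see \cite[App.~A]{DB26} and \cite[Sec.~3]{Ga26}. We do not
use that counterexample.

\medskip

The remaining difficulty lies with the affine varieties $G/H$, where $G$
and $H$ are both semisimple; here no Bruhat decomposition is available.
We replace the moving cell with a moving line in the Lie algebra of a
two-dimensional torus. The Jacobian of the resulting map has degree at
most $1$ along each line, so that its zeros can be avoided by an
exponential substitution, as in work of Buzzard and Lu \cite{BL00}. This
yields a local biholomorphism whose image contains a Zariski open subset
(Prop.~\ref{prop:dom}). We then enlarge the image by means of
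noninjective self-maps of $G/H$ (Prop.~\ref{prop:enl}).

\medskip

Section 1 is devoted to the approximation theorem, Section 2 to
complete varieties, and Section 3 to arbitrary homogeneous manifolds.
The latter section is independent of the first two, except for its final
step. Our methods leave open the following problems:

\smallskip

\noindent
A) Determine the noncomplete homogeneous varieties that admit an
algebraic \'etale parametrization.

\smallskip

\noindent
B) Does every complete nonsingular spherical variety of dimension at
least $2$ admit an algebraic \'etale parametrization?

\smallskip

Problem A contains the case of $\bA^2 \setminus \{0\}$, for which a
parametrization would contradict the Jacobian conjecture in dimension
$2$. In Problem B, our construction says nothing about toric varieties
whose connected automorphism group is the torus.

\bigskip

\noindent
{\bf Notation and conventions.}
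Varieties, algebraic groups and Lie groups are taken over $\bC$.
Compactness and convergence refer to the classical topology. A complex
manifold is {\it homogeneous} if some complex Lie group acts on it
holomorphically and transitively. A {\it flag variety} is a quotient of
a connected semisimple group by a parabolic subgroup. The Lie algebras
of $G, H, \ldots$ are denoted by $\fg, \fh, \ldots$; when $G$ acts on
$X$, we regard the elements of $\fg$ as vector fields on $X$. For
linear algebraic groups we refer to \cite{Hu75}, and for spherical
varieties to \cite{Ti11}.

\section{Curves in semisimple groups}
\label{sec:curves}

\subsection{Admissible curves}
\label{subsec:adm}

Let $G$ be a connected semisimple group. Choose opposite Borel subgroups
$B$, $B^-$ with unipotent radicals $U$, $U^-$. For each simple root
$\alpha$, choose root vectors $e_\alpha \in \fu$, $f_\alpha \in \fu^-$
such that $[e_\alpha,f_\alpha] = \alpha^\vee$, and put
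$$
f := \sum_\alpha f_\alpha .
$$
Throughout this section, $P \supseteq B$ denotes a parabolic subgroup
satisfying the following condition:

\smallskip

\noindent
$(*)$ {\it For any simple root $\alpha$, there is a simple root $\beta$
such that $f_\beta \in \fp$ and
$\langle \alpha, \beta^\vee \rangle \neq 0$.}

\smallskip

For example, $(*)$ holds for the maximal parabolic subgroup associated
with a simple root that lies in a simple factor of rank at least $2$.

We say that a morphism of varieties $g : \bA^1 \to G$ is an
{\it admissible curve} if
$$
g(t)^{-1} g'(t) \in f + \fp \quad \text{for all } t.
$$
Since $f$ is nilpotent, $t \mapsto \exp(tf)$ is admissible. We shall
modify it by means of unipotent subgroups that are transversal to $P$.
Call an element $\zeta \in \fp$ {\it mobile} if there is a unipotent
subgroup $N \subset G$ such that $\zeta \in \fn$ and $\fn + \fp = \fg$.
Mobile elements are nilpotent, and they form a set stable under scalar
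multiplication and under $\Ad(P)$.

\begin{lemma}\label{lem:span}
Let $J \subset \bR$ be a nonempty open interval.

\smallskip

\noindent
{\rm (i)} The elements $\Ad(\exp tf)\zeta$, where $t \in J$ and $\zeta$
is mobile, span $\fg$.

\smallskip

\noindent
{\rm (ii)} Any element of $G$ is a product $c_1 \cdots c_\ell$, where
\begin{equation}\label{eqn:ci}
c_i = \exp\bigl(\Ad(\exp t_i f)\zeta_i\bigr)
\end{equation}
for some $t_1 < \cdots < t_\ell$ in $J$ and some mobile elements
$\zeta_1,\ldots,\zeta_\ell$.
\end{lemma}

\begin{proof}
(i) The span $\fm$ of the mobile elements is an ideal of $\fp$. If
$f_\beta \in \fp$, then $f_\beta$ is mobile (take $N = U^-$), and hence
$\beta^\vee = [e_\beta,f_\beta]$ lies in $\fm$. By $(*)$, it follows
that $\fm$ contains every $e_\alpha$. Thus, $\fu \subseteq \fm$.

Since $\Ad(\exp tf)$ is polynomial in $t$, the span in (i) equals
$\sum_{k \geq 0} \ad(f)^k \fm$. Now $f$ is part of a principal
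$\mathfrak{sl}_2$-triple $(e,h,f)$ such that the centralizer $\fg^e$ is
contained in $\fu$, see \cite{Ko59}. As
$\fg = \sum_k \ad(f)^k \fg^e$, this proves (i).

(ii) Let $d := \dim G$ and cut $J$ into $2d$ consecutive subintervals.
Applying (i) to each of them in turn, we find $t_1 < \cdots < t_{2d}$
and mobile elements $\zeta_i$ such that the vectors
$x_i := \Ad(\exp t_i f)\zeta_i$ form two bases $(x_1,\ldots,x_d)$ and
$(x_{d+1},\ldots,x_{2d})$ of $\fg$. The morphism
$$
\bA^d \to G, \quad (s_1,\ldots,s_d) \mapsto
\exp(s_1x_1) \cdots \exp(s_dx_d)
$$
is \'etale at $0$, so that its image contains a dense Zariski open
subset of $G$. The same holds for the second basis. Finally, the
product of any two dense Zariski open subsets of $G$ is the whole group.
\end{proof}

\subsection{Approximation}
\label{subsec:app}

By a {\it system of discs}, we mean a finite family of pairwise disjoint
closed discs in $\bC$ with real centers. If $t_0 \in \bR$ belongs to
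none of them, then each disc lies either to the left or to the right of
$t_0$.

\begin{lemma}\label{lem:jump}
Consider an admissible curve $g$, a system of discs, a real number $t_0$
outside these discs, and a mobile element $\zeta$. Put
$\zeta_0 := \Ad(g(t_0))\zeta$. Then some sequence of admissible curves
converges uniformly to $g$ on the discs to the left of $t_0$, and to
$\exp(\zeta_0)\, g$ on the discs to the right of $t_0$.
\end{lemma}

\begin{proof}
Let $N$ be as in the definition of a mobile element, and put
$N_0 := g(t_0) N g(t_0)^{-1}$. The linear map
$$
L_t : \fn_0 \to \fg/\fp, \quad \eta \mapsto \Ad(g(t))^{-1}\eta + \fp
$$
depends polynomially on $t$. Moreover, $L_{t_0}$ is surjective and
vanishes at $\zeta_0$. Choose a complement $\fn_1$ of its kernel, and
let $\delta(t)$ be the determinant of $L_t\vert_{\fn_1}$, normalized so
that $\delta(t_0) = 1$. By Cramer's rule,
$$
\eta(t) := \delta(t) \bigl( \zeta_0 -
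(L_t\vert_{\fn_1})^{-1} L_t \zeta_0 \bigr)
$$
defines a polynomial map $\eta : \bA^1 \to \fn_0$. It satisfies
$\eta(t_0) = \zeta_0$ and $\Ad(g(t))^{-1}\eta(t) \in \fp$ for all $t$.

Choose a segment $[a,b] \subset \bR$ whose interior contains $t_0$ and
the real points of the discs. For any polynomial $q$, let
$\nu_q : \bC \to N_0$ be the solution of
\begin{equation}\label{eqn:ode}
\nu^{-1}\nu' = q\,\eta, \quad \nu(a) = 1.
\end{equation}
Then $\nu_q$ is a morphism of varieties. Indeed, in a faithful
representation where $N_0$ is unitriangular, it is a finite sum of
iterated integrals of polynomials. Also,
$$
(\nu_q g)^{-1}(\nu_q g)' = q \Ad(g)^{-1}\eta + g^{-1}g' \in f + \fp .
$$
Thus, the curve $\nu_q g$ is admissible.

Let $K$ be the union of $[a,b]$ and of the discs; its complement in
$\bC$ is connected. For small $\varepsilon > 0$, choose a continuous
function $q_\varepsilon \geq 0$ on $K$, supported in
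$[t_0 - \varepsilon, t_0 + \varepsilon]$ and having integral $1$ there.
By Mergelyan's theorem, $q_\varepsilon$ is a uniform limit on $K$ of
polynomials $q$. Every point of $K$ is joined to $a$ by a path of
bounded length in $K$. Hence the $\nu_q$ converge uniformly on $K$ to
the solution of (\ref{eqn:ode}) with $q_\varepsilon$ in place of $q$.
That solution equals $1$ on the discs to the left of $t_0$, and some
constant $\nu_\varepsilon$ on the other discs. Since
$\int q_\varepsilon = 1$ and
$\int q_\varepsilon \Vert \eta - \zeta_0 \Vert \to 0$, Gronwall's
inequality shows that $\nu_\varepsilon \to \exp(\zeta_0)$ as
$\varepsilon \to 0$. This yields the desired sequence.
\end{proof}

We may now prescribe an admissible curve, up to a small error, near
finitely many points:

\begin{proposition}\label{prop:app}
For any $\gamma_1,\ldots,\gamma_m \in G$, there is a sequence of
admissible curves $g_k$ such that
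$$
g_k(j + t) \to \gamma_j \exp(tf) \quad (j = 1,\ldots,m)
$$
uniformly for $\vert t \vert \leq 1/4$.
\end{proposition}

\begin{proof}
Consider real numbers $t_1 < \cdots < t_\ell$ and mobile elements
$\zeta_1,\ldots,\zeta_\ell$, and define $c_1,\ldots,c_\ell$ by
(\ref{eqn:ci}). Given a system of discs that avoids the $t_i$, let
$\psi$ be the map defined on each disc by
$$
\psi(t) := c_1 \cdots c_i \exp(tf),
$$
where $i$ is the number of points among $t_1,\ldots,t_\ell$ that lie to
the left of this disc. We claim that $\psi$ is a uniform limit of
admissible curves.

We argue by induction on $\ell$, the case $\ell = 0$ being clear. Add to
the system a small disc centered at $t_\ell$, and apply the induction
hypothesis to $t_1,\ldots,t_{\ell-1}$. We obtain admissible curves $g_k$
that converge to $\psi$ on the discs to the left of $t_\ell$. At
$t_\ell$ and on the discs to its right, they converge to $c\exp(tf)$,
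where $c := c_1 \cdots c_{\ell-1}$. In particular,
$$
\exp\bigl(\Ad(g_k(t_\ell))\zeta_\ell\bigr) \to c\, c_\ell\, c^{-1}.
$$
So the claim follows from Lemma \ref{lem:jump}, applied to each $g_k$,
the original system of discs, $t_\ell$ and $\zeta_\ell$.

Now take the discs of radius $1/4$ centered at $1,\ldots,m$. Apply Lemma
\ref{lem:span}(ii) to each interval $(j - 3/4, j - 1/4)$ in turn. This
yields $t_i$ and $\zeta_i$ such that, for every $j$, the ordered product
of the $c_i$ with $t_i < j$ equals $\gamma_j \exp(-jf)$. Then
$\psi(j+t) = \gamma_j \exp(tf)$.
\end{proof}

\section{Complete varieties}
\label{sec:complete}

\subsection{Moving a hypersurface}
\label{subsec:mh}

We keep the notation $G$, $P$, $f$ of Section \ref{sec:curves}, and
consider a nonsingular $G$-variety $X$. By a {\it transversal}, we mean
a nonsingular, locally closed subvariety $C \subset X$ of codimension
$1$, such that the closure $\overline{C}$ is $P$-stable and the vector
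field $f$ is nowhere tangent to $C$. For any admissible curve $g$, put
$$
\varphi_g : \bA^1 \times C \to X, \quad (t,c) \mapsto g(t) \cdot c .
$$

\begin{theorem}\label{thm:sweep}
Assume that $P$ satisfies $(*)$, and let $C \subset X$ be a transversal.

\smallskip

\noindent
{\rm (i)} The morphism $\varphi_g$ is \'etale for any admissible curve
$g$.

\smallskip

\noindent
{\rm (ii)} Let $G' \subseteq G$ be an open subset and
$K \subseteq G' \cdot C$ a compact subset. Then there is an admissible
curve $g$ such that every point of $K$ is of the form $\varphi_g(t,c)$
with $g(t) \in G'$.

\smallskip

\noindent
{\rm (iii)} If $X$ is complete and $C$ meets every closed $G$-orbit,
then $\varphi_g$ is surjective for some admissible curve $g$.
\end{theorem}

\begin{proof}
(i) Compose the differential of $\varphi_g$ at $(t,c)$ with that of
$g(t)^{-1}$. The resulting map restricts to the inclusion on $T_cC$, and
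sends $\partial/\partial t$ to the value at $c$ of the vector field
$g(t)^{-1}g'(t)$. This value does not lie in $T_cC$, since $\fp$ is
tangent to $C$ and $f$ is not.

(ii) Write each $x \in K$ as $\gamma_x \cdot c_x$, where
$\gamma_x \in G'$ and $c_x \in C$. By (i), the map
$\psi_x(t,c) := \gamma_x \exp(tf) \cdot c$ is a local biholomorphism.
Choose a compact neighborhood $Q_x$ of $(0,c_x)$ on which
$\vert t \vert \leq 1/4$ and $\gamma_x \exp(tf) \in G'$. By the inverse
function theorem, $x$ has a neighborhood $V_x$ which is contained in
$\psi(Q_x)$ for any holomorphic map $\psi$ sufficiently close to
$\psi_x$ on $Q_x$. Cover $K$ with $V_{x_1},\ldots,V_{x_m}$, and apply
Proposition \ref{prop:app} to $\gamma_{x_1},\ldots,\gamma_{x_m}$. Then
$g := g_k$ has the required property for $k \gg 0$.

(iii) The action map $G \times C \to X$ is smooth, since $f$ is nowhere
tangent to $C$. So $G \cdot C$ is Zariski open. Its complement is
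$G$-stable and contains no closed orbit, and hence is empty. Now apply
(ii) to $G' = G$ and $K = X$.
\end{proof}

\subsection{Flag varieties}
\label{subsec:fv}

Let $X = G/Q$ be a flag variety of dimension $n$ with base point $o$,
where $G$ is simply connected and $Q \supseteq B^-$. Let $\alpha$ be a
simple root such that $e_\alpha$ is not in the Lie algebra of $Q$. Denote
by $\omega_\alpha$ the corresponding fundamental weight, by $s_\alpha$
the reflection, and by $P \supseteq B$ the maximal parabolic subgroup
with $f_\alpha \notin \fp$.

\begin{lemma}\label{lem:cell}
The Schubert cell $C := U s_\alpha \cdot o \cong \bA^{n-1}$ is a
transversal.
\end{lemma}

\begin{proof}
Let $V$ be the simple $G$-module with a lowest weight vector $v_0$ of
weight $-\omega_\alpha$. There is an equivariant morphism
$X \to \bP(V)$ sending $o$ to $[v_0]$. Let $s \in V^*$ be a highest
weight vector; it is an eigenvector of $P$. Any point of $C$ is mapped
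to $[u v_1]$ for some $u \in U$, where $v_1 := e_\alpha v_0$. Since
$u v_1 - v_1$ is a sum of vectors of weights strictly higher than that
of $v_1$, we have
$$
s(u v_1) = 0, \quad s(f u v_1) = s(f_\alpha e_\alpha v_0) \neq 0 .
$$
Thus, $\overline{C}$ is an irreducible component of the zero set of $s$
in $X$, and hence is $P$-stable. Moreover, the derivative of $s$ along
$f$ vanishes nowhere on $C$.
\end{proof}

\begin{example}\label{ex:root}
Let $X = \bP(V) = \bP^n$. The map $v \mapsto s(\exp(-tf)v)$ identifies
$V$ with the space of polynomials in $t$ of degree at most $n$. For
$g(t) = \exp(tf)$, the variety $\bA^1 \times C$ is then the set of pairs
consisting of a nonzero polynomial, up to a scalar, and a simple root of
it. So $\varphi_g$ misses exactly the polynomials having no simple root.
In particular, the modifications of Section \ref{sec:curves} are needed
already in this case.
\end{example}

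Condition $(*)$ fails when $\alpha$ lies in a factor of rank $1$. For
this reason, products of projective lines require an additional
argument.

\begin{proposition}\label{prop:lines}
The variety $(\bP^1)^n$ admits an algebraic \'etale parametrization for
any $n \geq 2$.
\end{proposition}

\begin{proof}
Let $X_1 \subset \bP^4$ be the quadric $x_0x_4 + x_1x_3 + x_2^2 = 0$,
and $Y \cong \bP^1 \times \bP^1$ a nonsingular hyperplane section,
defined by a linear form $\ell$. Consider the flag variety
$X := X_1 \times (\bP^1)^{n-2}$ under
$G := \Spin_5 \times \SL_2^{n-2}$, and its subvariety
$$
K := Y \times (\bP^1)^{n-2} \cong (\bP^1)^n .
$$
Apply Lemma \ref{lem:cell} to the simple root of $\Spin_5$ associated
with $X_1$. Then $P$ satisfies $(*)$, and for a suitable choice of $B$
we have $C = C_1 \times \bA^{n-2}$, where
$$
C_1 = \{ [0:1:u:-u^2:v] ~\vert~ (u,v) \in \bA^2 \}.
$$
The closure of $C_1$ is the section of $X_1$ by its tangent hyperplane
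at $z := [0:0:0:0:1]$.

Let $G'$ be the set of those $\gamma \in G$ whose first component
$\gamma_1$ satisfies $\gamma_1 \cdot z \notin Y$. We check that
$K \subseteq G' \cdot C$. Any $y \in Y$ lies on infinitely many lines of
$X_1$, and only two of them are contained in $Y$. So $y$ is joined to
some $z' \notin Y$ by a line of $X_1$. By Witt's theorem, some
$\gamma_1 \in \Spin_5$ maps $z$ to $z'$ and $[0:1:0:0:0]$ to $y$, as
required.

Let $g$ be as in Theorem \ref{thm:sweep}(ii), with first component
$g_1$. Write
$$
\ell\bigl(g_1(t) \cdot (0,1,u,-u^2,v)\bigr) = a(t)\,v - q(t,u),
$$
and let $S \subset \bA^3$ be the zero scheme of this polynomial. Then
$\varphi_g$ restricts to an \'etale morphism
$S \times \bA^{n-2} \to K$; in particular, $S$ is nonsingular. Since
$g(t) \in G'$ if and only if $a(t) \neq 0$, this morphism remains
surjective on the open subset where $a \neq 0$. Thus, it suffices to
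construct an \'etale morphism $\bA^2 \to S$ whose image contains
$S \cap \{a \neq 0\}$.

Let $t_0$ be a root of $a$, so that $z' := g_1(t_0) \cdot z$ lies in
$Y$. The intersection of $Y$ with the cone
$g_1(t_0) \cdot \overline{C_1}$ is the section of $Y$ by its tangent
plane at $z'$, and hence consists of two distinct lines. These
correspond to the zeros in $\bP^1$ of $q(t_0,u)$, regarded as a binary
quadratic form. So $q(t_0,u)$ has a simple root in $\bA^1$. By Hensel's
lemma and the Chinese remainder theorem, there is a polynomial $r(t)$
such that $a(t)$ divides $q(t,r(t))$, and
$\partial q/\partial u$ is nonzero at $(t_0,r(t_0))$ for every root
$t_0$ of $a$. Therefore,
$$
\iota(t,w) := \Bigl( t,\; r(t) + a(t)w,\;
\frac{q(t, r(t) + a(t)w)}{a(t)} \Bigr)
$$
defines a morphism $\iota : \bA^2 \to S$, which is an isomorphism over
$\{a \neq 0\}$. If $a(t_0) = 0$, then $(t,v)$ are local coordinates on
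$S$ at $\iota(t_0,w)$, and
$$
\frac{\partial (v \circ \iota)}{\partial w}(t_0,w) =
\frac{\partial q}{\partial u}(t_0,r(t_0)) \neq 0 .
$$
Hence $\iota$ is \'etale everywhere.
\end{proof}

We now obtain our first main result:

\begin{theorem}\label{thm:flag}
The following conditions are equivalent for a complete homogeneous
variety $X$ of dimension $n \geq 1$:

\smallskip

\noindent
{\rm (i)} There is a surjective \'etale morphism $\bA^n \to X$.

\smallskip

\noindent
{\rm (ii)} $X$ is a flag variety and $n \geq 2$.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) By the Borel--Remmert theorem (see
\cite[Thm.~1.4.3]{Br07} for an algebraic proof), $X$ is the product of
an abelian variety and a flag variety. The first factor is a point,
since any morphism from $\bA^n$ to an abelian variety is constant. Next,
an \'etale morphism $\bA^1 \to \bP^1$ of degree $d$ extends to a self-map
of $\bP^1$ that is ramified at most at $\infty$. Then
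$2d - 2 \leq d - 1$ by the Riemann--Hurwitz formula. So $d = 1$, and the
morphism is not surjective.

(ii)$\Rightarrow$(i) Write $X = G/Q$, where every simple factor of $G$
acts nontrivially. If all these factors have rank $1$, then Proposition
\ref{prop:lines} applies. Otherwise, we may choose $\alpha$ in a factor
of rank at least $2$. Then $P$ satisfies $(*)$, and we conclude by Lemma
\ref{lem:cell} and Theorem \ref{thm:sweep}.
\end{proof}

\subsection{Wonderful varieties}
\label{subsec:wv}

Let $X$ be a wonderful variety under a simply connected semisimple group
$G$ whose center acts trivially. We recall some facts from
\cite{Lu01} and \cite[\S 30]{Ti11}. The variety $X$ is nonsingular and
projective. It has a unique closed orbit, and hence a unique
$B^-$-fixed point $z$. The weights of the torus $B \cap B^-$ in $T_zX$
consist of certain positive roots (the weights of $T_z(G \cdot z)$) and
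of the spherical roots; the latter are nonzero sums of simple roots.

A simple root $\alpha$ has {\it type $b$} if it is a weight of
$T_z(G \cdot z)$ and neither $\alpha$ nor $2\alpha$ is a spherical root.
Then exactly one $B$-stable prime divisor $D$ is moved by $\alpha$, that
is, is not stable under the corresponding minimal parabolic subgroup.
Let $I$ be the set of simple roots that move $D$. Either
$I = \{\alpha\}$ and no spherical root is supported in $I$, or
$I = \{\alpha,\alpha'\}$, where $\alpha'$ is orthogonal to $\alpha$ and
$\alpha + \alpha'$ is the unique spherical root supported in $I$. In
both cases, the canonical section $s$ of $\cO_X(D)$ does not vanish at
$z$, and is a $B$-eigenvector of weight
$\sum_{\beta \in I} \omega_\beta$.

\begin{theorem}\label{thm:won}
With the above notation, assume that $G$ has no simple factor of rank
$1$ and that some simple root has type $b$. Then $X$ admits an algebraic
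\'etale parametrization.
\end{theorem}

\begin{proof}
Let $P$ be the stabilizer of $D$. Each root in $I$ has a neighbor in the
Dynkin diagram, and this neighbor is not in $I$. Hence $P$ satisfies
$(*)$.

Choose a one-parameter subgroup $\lambda$ of $B \cap B^-$ which is zero
on $I$ and positive on the other simple roots. Let $L$ be its
centralizer, and $F$ the component of its fixed point set that contains
$z$. This is the localization of $X$ at $I$ in the sense of \cite{Lu01}.
If $I = \{\alpha\}$, then $F = L \cdot z \cong \bP^1$. Otherwise, $F$ is
the wonderful $\SL_2 \times \SL_2$-variety with unique spherical root
$\alpha + \alpha'$, namely, the projective space $\bP^3$ of $2 \times 2$
matrices. Since $\lambda$ has nonnegative weights in $T_zX$, the set
$$
X^+ := \{ x \in X ~\vert~ \lim_{t \to 0} \lambda(t) \cdot x \in F \}
$$
is Zariski open in $X$, and the limit map $\pi : X^+ \to F$ is a Zariski
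locally trivial fibration in affine spaces, by \cite{BB73}.

Let $V$ be the $L$-module generated by $s$. It is simple of dimension
$\dim F + 1$, and contains the linearly independent sections $s$ and
$f s = \sum_{\beta \in I} f_\beta s$. The line bundle $\cO_X(D)$ has
degree $1$ on the line of $F$ through $z$ and $s_\alpha \cdot z$. As
$s(z) \neq 0$, restriction identifies $V$ with $H^0(F,\cO(1))$.
Moreover, $\lambda$ acts on $V$ by scalars. So $V$ has no base point in
$X^+$, and the associated morphism $X^+ \to \bP(V^*) = F$ equals $\pi$.
It follows that
$$
C := \{ x \in X^+ ~\vert~ s(x) = 0,\ (fs)(x) \neq 0 \}
$$
is the preimage under $\pi$ of a point or of an affine plane. Any
Zariski locally trivial fibration in affine spaces over $\bA^2$ is a
vector bundle \cite{BCW77}, and hence is trivial. Thus, $C$ is an affine
space.

By construction, $C$ is open in $D$ and $f$ is nowhere tangent to $C$.
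Also, $C$ contains the point $s_\alpha \cdot z$ of the closed orbit.
Indeed, up to a scalar, $f_\alpha s$ is the only weight vector of $V$
that does not vanish at this point. So Theorem \ref{thm:sweep} applies.
\end{proof}

\begin{corollary}\label{cor:group}
The wonderful compactification of any adjoint semisimple group admits
an algebraic \'etale parametrization.
\end{corollary}

\begin{proof}
By taking products, we may assume that the group is simple. For
$\PGL_2$, the compactification is $\bP^3$ and Theorem \ref{thm:flag}
applies. In higher rank, we use Theorem \ref{thm:won}. The spherical
roots are the sums $\alpha + \alpha'$ of matching simple roots of the
two copies of the group, so that all simple roots have type $b$.
\end{proof}

\begin{remark}
Theorem \ref{thm:won} also applies to the variety of complete skew forms
on $\bC^{2m}$, where $m \geq 2$. It does not apply to the variety of
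complete quadrics, whose spherical roots are the doubles of the simple
roots.
\end{remark}

\section{Homogeneous manifolds}
\label{sec:hom}

\subsection{Preliminaries}
\label{subsec:prel}

We begin with a way of avoiding subsets of codimension $2$. It rests on
general linear projections, as does the study of their complements in
\cite{Wi90}.

\begin{lemma}\label{lem:torus}
If $W \subset \bA^k$ is Zariski closed of codimension at least $2$, then
$\bA^k \setminus W$ contains a Zariski open subset isomorphic to
$\bG_m^k$.
\end{lemma}

\begin{proof}
We argue by induction on $k$; if $k \leq 1$, then $W$ is empty. A
general linear projection $p : \bA^k \to \bA^{k-1}$ is finite on $W$,
and maps the components of dimension $k-2$ birationally to pairwise
distinct hypersurfaces. So there is a closed subset
$W' \subset \bA^{k-1}$ of codimension at least $2$, outside of which
$p\vert_W$ is a closed immersion. Choose an open subset
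$Z' \cong \bG_m^{k-1}$ of $\bA^{k-1} \setminus W'$, and write
$p^{-1}(Z') = Z' \times \bA^1$. As $Z'$ is affine, the last coordinate
agrees on $W \cap p^{-1}(Z')$ with a regular function on $Z'$. The
complement of the graph of that function in $Z' \times \bA^1$ is the
desired subset.
\end{proof}

Next, we record two classical examples in one variable; see also
\cite[Sec.~6]{CW15} for locally biholomorphic surjections onto $\bC^n$.
Put
$$
E(w) := \int_0^w e^{u^2}\,du, \quad
E_1(w) := -\frac{1}{w} + \int_0^w \frac{e^{u^2} - 1}{u^2}\,du .
$$

\begin{lemma}\label{lem:E}
{\rm (i)} The entire function $E$ has no critical point, and takes every
value infinitely often.

\smallskip

\noindent
{\rm (ii)} The map $E_1 : \bC \to \bP^1$ is surjective and locally
biholomorphic.
\end{lemma}

\begin{proof}
Both functions are odd and have an isolated essential singularity at
$\infty$. By Picard's theorem, each of them takes every nonzero complex
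value infinitely often.

(i) If $E$ had finitely many zeros, then $E = R e^{S}$ for some
polynomials $R$, $S$, by Hadamard's theorem. Both are nonconstant, since
$E(0) = 0$ and $E$ is transcendental. But then
$E' = (R' + RS')e^{S}$ would have a zero, whereas $E'(w) = e^{w^2}$.

(ii) The function $E_1$ has a simple pole at $0$, and
$E_1'(w) = e^{w^2}/w^2$. On the positive real axis, it increases from
$-\infty$ to $+\infty$; thus, it also takes the value $0$.
\end{proof}

\subsection{Varieties with an invariant volume form}
\label{subsec:vol}

In this subsection, $X$ denotes a nonsingular affine variety of
dimension $n \geq 2$ satisfying the following two conditions:

\smallskip

\noindent
(a) The torus $T := \bG_m^2$ acts on $X$ with finite kernel, and
preserves a nowhere vanishing regular $n$-form $\Omega$.

\smallskip

\noindent
(b) There is a morphism $\pi : \bA^M \to X$ which is smooth outside a
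closed subset of codimension at least $2$.

\smallskip

Let $v_1$, $v_2$ be the vector fields associated with the two factors of
$T$. Denote by $\Omega_1$, $\Omega_2$ the contractions of $\Omega$ with
them, and put $\Omega_{12} := \Omega(v_1,v_2,\ldots)$. Any morphism
$\sigma : \bA^{n-1} \to X$ defines a polynomial vector field $\xi$ on
$\bA^{n-1}$ via
\begin{equation}\label{eqn:xi}
dy \wedge \sigma^*\Omega_{12} = \xi(y)\, dz
\quad \text{for all functions } y,
\end{equation}
where $dz$ denotes the standard volume form of $\bA^{n-1}$.

\begin{lemma}\label{lem:gen}
One may choose $\sigma$ and a polynomial $y$ on $\bA^{n-1}$ such that
the common zero set of $\xi(y)$ and $\xi^2(y)$ has codimension at least
$2$.
\end{lemma}

\begin{proof}
The set $X' \subset X$ where $v_1$, $v_2$ are linearly dependent is the
union of the fixed point sets of finitely many one-dimensional subtori.
Such a subtorus acts nontrivially on the tangent space at each of its
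fixed points, and with determinant $1$ since it preserves $\Omega$. So
it has at least two nonzero weights there. Hence $X'$ has codimension at
least $2$. By (b), the same holds for the union $W_0$ of $\pi^{-1}(X')$
and of the critical set of $\pi$.

We look for $\sigma$ of the form $\pi \circ \ell$, where
$\ell : \bA^{n-1} \to \bA^M$ is an affine-linear map. For fixed $z$, the
assignment $\ell \mapsto (\ell(z), d\ell)$ identifies the space of these
maps with $\bA^M \times \Hom(\bC^{n-1},\bC^M)$. If
$\ell(z) \notin W_0$, then $\xi$ vanishes at $z$ if and only if the map
$$
d\pi \circ d\ell : \bC^{n-1} \to
T_{\sigma(z)}X/\langle v_1,v_2 \rangle \cong \bC^{n-2}
$$
is not surjective. This is a condition of codimension at least $2$ on
$d\ell$. Thus, the pairs $(\ell,z)$ such that $\xi$ vanishes at $z$ form
a set of codimension at least $2$. So for a general $\ell$, the zero set
of $\xi$ has codimension at least $2$.

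Fix such an $\ell$, and a point $z$ where $\xi \neq 0$. On the space of
polynomials $y$ of degree at most $2$, the linear forms $\xi(y)(z)$ and
$\xi^2(y)(z)$ are independent. Indeed, it suffices to evaluate them at
$u$ and $u^2$, where $u$ is an affine function with $u(z) = 0$ and
$\xi(u)(z) = 1$. The same count of dimensions shows that a general $y$
has the required property.
\end{proof}

\begin{proposition}\label{prop:dom}
There is a locally biholomorphic map $\bC^n \to X$ whose image contains
a nonempty Zariski open subset.
\end{proposition}

\begin{proof}
Choose $\sigma$ and $y$ as in Lemma \ref{lem:gen}, and put
$a := \xi(y)$. By Lemma \ref{lem:torus}, there is a Zariski open subset
$Z \cong \bG_m^{n-1}$ of $\bA^{n-1}$ on which $a$ and $\xi(a)$ have no
common zero. Consider the map
$$
\mu : \bC^2 \times Z \to X, \quad
(A_1,A_2,z) \mapsto (e^{A_1},e^{A_2}) \cdot \sigma(z).
$$
Since $\Omega$ is $T$-invariant and $\dim Z = n-1$, we have
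\begin{equation}\label{eqn:mu}
\mu^*\Omega = dA_1 \wedge dA_2 \wedge \sigma^*\Omega_{12}
+ dA_1 \wedge \sigma^*\Omega_1 + dA_2 \wedge \sigma^*\Omega_2 .
\end{equation}
Given $h \in \cO(Z)$, we restrict $\mu$ to a family of lines in $\bC^2$
by putting
$$
\Phi : \bC \times Z \to X, \quad
(s,z) \mapsto \mu\bigl(s,\, y(z)s + h(z),\, z\bigr).
$$
Define $b \in \cO(Z)$ by
$\sigma^*\Omega_1 + y\,\sigma^*\Omega_2 = b\,dz$. Then (\ref{eqn:xi})
and (\ref{eqn:mu}) yield
$$
\Phi^*\Omega = \bigl(as + \xi(h) + b\bigr)\, ds \wedge dz .
$$
By the Nullstellensatz, $1 - b = c\,\xi(a) + c'a$ for some
$c,c' \in \cO(Z)$. Take $h := ca$ and put $r := \xi(c) - c'$. Then
$$
\Phi^*\Omega = \bigl(1 + a(s + r)\bigr)\, ds \wedge dz .
$$
So $\Phi$ is locally biholomorphic on the set
$Y := \{ 1 + a(s+r) \neq 0 \}$. Moreover, the map
$$
\bC \times Z \to Y, \quad (w,z) \mapsto
\Bigl( \frac{e^{a(z)w} - 1}{a(z)} - r(z),\; z \Bigr)
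$$
is holomorphic (the fraction being $w$ where $a = 0$), surjective and
locally biholomorphic. Since $Z$ is covered by $\bC^{n-1}$, it remains
to show that $\Phi(Y)$ contains a nonempty Zariski open subset.

The set $Z_1 := Z \cap \{a \neq 0\}$ is nonempty, as $a$ and $\xi(a)$
have no common zero in $Z$. By (\ref{eqn:mu}), we have
$dy \wedge \mu^*\Omega = a\, dA_1 \wedge dA_2 \wedge dz$. Hence the
morphism
$$
T \times Z_1 \to X \times \bA^1, \quad
(t,z) \mapsto (t \cdot \sigma(z), y(z))
$$
is \'etale, and its image is Zariski open. So this image contains
$X_0 \times \{q\}$ for some {\it integer} $q$ and some nonempty Zariski
open subset $X_0 \subseteq X$. We claim that $X_0 \subseteq \Phi(Y)$.

Let $x \in X_0$. By the inverse function theorem, there is a holomorphic
map $u \mapsto (A_1(u),A_2(u),z(u))$ from a neighborhood of $q$ in $\bC$
to $\bC^2 \times Z_1$, such that
$$
\mu(A_1(u),A_2(u),z(u)) = x, \quad y(z(u)) = u .
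$$
By Rouch\'e's theorem, the equation
$$
u - q + \frac{uA_1(u) + h(z(u)) - A_2(u)}{2\pi i k} = 0
$$
has a solution $u_k$ for every large integer $k$, and we may assume that
$u_k \to q$. Put $z_k := z(u_k)$ and $s_k := A_1(u_k) + 2\pi i k$. Then
the equation reads
$$
y(z_k)s_k + h(z_k) = A_2(u_k) + 2\pi i kq ,
$$
so that $\Phi(s_k,z_k) = x$. Finally, $z_k$ converges in $Z_1$ while
$s_k \to \infty$. Thus, $(s_k,z_k) \in Y$ for $k \gg 0$, which proves
the claim.
\end{proof}

\subsection{Enlarging the image}
\label{subsec:enl}

We now show that the conclusion of the above proposition implies
surjectivity for a suitable map, in the presence of a transitive
semisimple group.

\begin{proposition}\label{prop:enl}
Let $X$ be an affine variety of dimension $n \geq 1$, homogeneous under
a connected semisimple group $G$. If the image of some locally
biholomorphic map $\bC^n \to X$ contains a nonempty Zariski open subset,
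then $X$ admits a holomorphic \'etale parametrization.
\end{proposition}

\begin{proof}
Choose a subgroup $N \cong \bG_a$ of $G$ whose Lie algebra has a nonzero
projection to every simple factor of $\fg$. Its conjugates generate
$G$. In particular, $N$ acts nontrivially on $X$, via a locally
nilpotent derivation $\partial$ of $\cO(X)$. So there is $p \in \cO(X)$
such that $F := \partial p$ is nonzero and $N$-invariant. As
$E(w) - w$ is divisible by $w^3$, the function
$$
\tau := \frac{E(Fp) - Fp}{F^2}
$$
is holomorphic on $X$, and vanishes where $F$ does. Define
$$
\Psi : X \to X, \quad x \mapsto \tau(x) \cdot x,
$$
where $\tau(x)$ is regarded as an element of $N$. The differential of
$\Psi$ at $x$ is the composition of $\id + \partial \otimes d\tau$ with
the differential of the automorphism $\tau(x)$. The first map has
determinant $1 + \partial \tau = E'(Fp)$, which vanishes nowhere. Hence
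$\Psi$ is locally biholomorphic.

The map $\Psi$ is the identity on $\{F = 0\}$. Any other $N$-orbit is an
affine line with coordinate $Fp$, on which $\Psi$ acts as $E$. By Lemma
\ref{lem:E}(i), $\Psi$ maps any cofinite subset of that orbit onto the
whole orbit. Thus, for any Zariski open subset $X_0 \subseteq X$,
\begin{equation}\label{eqn:psi}
\Psi(X_0) = X_0 \cup N \cdot (X_0 \cap \{F \neq 0\}).
\end{equation}
This set is Zariski open and contains $X_0$.

Among the Zariski open subsets that are contained in the image of some
locally biholomorphic map $\bC^n \to X$, choose a maximal one, $X_0$. By
(\ref{eqn:psi}) and maximality, $g \Psi g^{-1}(X_0) = X_0$ for all
$g \in G$. Let $x \in X \setminus X_0$. By (\ref{eqn:psi}) again, the
orbit $gNg^{-1} \cdot x$ is contained in $X \setminus X_0$ whenever
$F(g^{-1} \cdot x) \neq 0$. These $g$ form a dense subset of $G$, so
that the inclusion holds for all $g$. Thus, $X \setminus X_0$ is
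$G$-stable, and hence empty.
\end{proof}

\subsection{The general case}
\label{subsec:gc}

We may now prove our second main result:

\begin{theorem}\label{thm:hom}
Every connected homogeneous complex manifold $X$ of dimension $n$ is the
image of a locally biholomorphic map $\bC^n \to X$.
\end{theorem}

\begin{proof}
We argue by induction on $n$, and assume that $n \geq 1$. Write
$X = G/H$, where $G$ is connected and simply connected, and $\fh$
contains no nonzero ideal of $\fg$. Replacing $X$ with a covering space,
we may assume that $H$ is connected.

Suppose first that $\fh \subsetneq \fk \subsetneq \fg$ for some complex
subalgebra $\fk$. If $\fk$ is an ideal, let $K$ be the corresponding
connected normal subgroup; it is closed, since $G$ is simply connected.
Otherwise, let $K$ be the neutral component of $N_G(\fk)$. In both
cases, $K$ is a closed connected complex subgroup containing $H$, and
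$G/K$, $K/H$ have dimension less than $n$. So they admit holomorphic
\'etale parametrizations. Pull back the principal bundle $G \to G/K$
under a parametrization $\bC^k \to G/K$. The resulting bundle is
holomorphically trivial, by Grauert's theorem \cite{Gr58}. This yields a
surjective, locally biholomorphic map $\bC^k \times K/H \to X$, and
hence the assertion.

So we may assume that $\fh$ is a maximal subalgebra. If $\fg$ contains a
nonzero abelian ideal $\fa$, then $\fa + \Ad(g)\fh = \fg$ for all
$g \in G$. Thus, all orbits of the vector group $\fa$ in $X$ are open,
and this group acts transitively. Its orbit map, restricted to a
complement of $\fa \cap \fh$, is a holomorphic \'etale parametrization.

It remains to consider the case where $G$ is semisimple, and hence
algebraic. Then $\fh$ is nonzero and is not an ideal. By maximality,
$H$ is the neutral component of $N_G(\fh)$, so that $H$ is algebraic as
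well.

If the radical of $H$ is nontrivial, then $H$ is contained in a proper
parabolic subgroup. Indeed, this follows from \cite[\S 30.3]{Hu75} when
$H$ is not reductive, and otherwise $H$ centralizes a nontrivial torus.
Thus, $X$ is a flag variety, and we conclude by Theorem \ref{thm:flag}
if $n \geq 2$, and by Lemma \ref{lem:E}(ii) if $n = 1$.

Finally, suppose that $H$ is semisimple. Then $X$ is affine, and carries
a $G$-invariant volume form since $H$ has no nontrivial character. Also,
$G$ has rank at least $2$ and acts with finite kernel. Hence $n \geq 2$
and condition (a) of Subsection \ref{subsec:vol} holds. To check (b),
choose a basis $x_1,\ldots,x_d$ of $\fg$ consisting of nilpotent
elements. The morphism
$$
\theta : \bA^d \to G, \quad
s \mapsto \exp(s_1x_1) \cdots \exp(s_dx_d)
$$
is \'etale outside a proper closed subset $W$. So the morphism
$$
\pi : \bA^d \times \bA^d \to X, \quad
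(s,s') \mapsto \theta(s)\theta(s')H
$$
is smooth outside $W \times W$, which has codimension at least $2$. Now
Propositions \ref{prop:dom} and \ref{prop:enl} complete the proof.
\end{proof}

\end{document}
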